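# Transcendence of crystalline periods of abelian varieties: Katz's $E_2$, lifting of endomorphisms, and $p$-adic beta values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative crystalline analogue of Wüstholz's theorem on linear relations between periods of abelian varieties. It follows that Katz's $p$-adic Eisenstein series $E_2$ is transcendental at every non-CM elliptic curve over $\overline{\mathbb Q}$ with good ordinary reduction. We also answer a question of Ancona and Frățilă on lifting endomorphisms, and decide which $p$-adic beta values are transcendental. The proof uses denominators of Apéry type, as in Cohen and Zudilin's approach to gamma quotients, and combines them with a new estimate on a $p$-adic tube.

## 1. Introduction

Fix a prime $p$ and an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$, with $|p|=1/p$. "Algebraic" and "transcendental" always mean over $\mathbb Q$. Abelian varieties $X/\overline{\mathbb Q}$ are assumed to have good reduction $X_0/\overline{\mathbb F}_p$. We write $\operatorname{Hom}^0=\operatorname{Hom}\otimes\mathbb Q$.

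Put $H_{dR}(X)=H^1_{dR}(X/\overline{\mathbb Q})$. For an abelian variety $Y/\overline{\mathbb F}_p$, let $H(Y)$ be its first crystalline cohomology with coefficients in $\overline{\mathbb Q}_p$. By [BO],
$$H(X_0)=H_{dR}(X)\otimes\overline{\mathbb Q}_p .$$
A homomorphism between reductions therefore has a $p$-adic matrix in algebraic de Rham bases. Its entries are $p$-adic periods in the sense of André [And, AF].

### 1.1. The problems and what was known

**Katz's $E_2$.** Let $E:y^2=4x^3-g_2x-g_3$ be defined over $\overline{\mathbb Q}$ with ordinary reduction, and put $\omega=dx/y$, $\eta=x\,dx/y$. The unit-root line of Frobenius is spanned by $\eta-\frac1{12}E_2(E,\omega)\,\omega$.

The value $E_2(E,\omega)$ is algebraic if $E$ has complex multiplication (CM) [Ka]. The converse is the $p$-adic form of a question going back to Katz. For multiplicative reduction, transcendence follows from work of Bertrand [Ber]. For good reduction, even the non-vanishing of $E_2(E,\omega)$ for non-CM curves is posed as open by Sebbar and Besrour [SB, Question 8.13]. They and Mohajer [Mo] obtain results conditional on a period conjecture.

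**Lifting.** Ancona and Frățilă [AF, Question 3.4] ask whether an endomorphism of $X_0$ lifts up to isogeny as soon as its de Rham matrix is rational over the number field of definition. They prove a partial result [AF, Proposition 3.5]. For a non-CM elliptic curve over a quadratic field, supersingular at an inert prime, some endomorphism of the reduction has a matrix not defined over that field. The complex analogue of their question is a theorem [Wü, Bo].

**Gamma values.** Let $\Gamma_p$ be Morita's gamma function. By Gross and Koblitz [GK], $\Gamma_p(a/m)$ is algebraic if $p\equiv1\pmod m$. Ancona [Anc, Remarque 7.15] names supersingular elliptic curves as the first interesting open case of the $p$-adic period conjecture, and with them the transcendence of $\Gamma_p(1/3)$ for $p\equiv2\pmod 3$.

The known $p$-adic analytic subgroup theorem [FP] concerns logarithms of algebraic points and does not apply to these numbers.

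### 1.2. New results

Call a homomorphism $f:Y\to X_0$ **generic** if $q_0\circ f\ne0$ for every nonzero quotient $q:X\to X'$ over $\overline{\mathbb Q}$.

Fix bases of $H_{dR}(X)$ and $H(Y)$, and let $\|\cdot\|$ denote the $p$-adic maximum norms. A nonzero $\xi\in H_{dR}(X)$ defines a projective point. Let $\deg\xi$ be its degree over $\mathbb Q$ and $h(\xi)$ its absolute logarithmic height.

**Theorem 1.** *If $f:Y\to X_0$ is generic, then $f^*\xi\neq0$ for every nonzero $\xi\in H_{dR}(X)$. More precisely, for each $d$ there is a constant $C$ such that*
$$\|f^*\xi\|\ \ge\ e^{-C(1+h(\xi))}\,\|\xi\|\qquad\text{whenever }\deg\xi\le d. \tag{1}$$

Call $\theta\in\overline{\mathbb Q}_p$ **strongly transcendental** if for each $d$ there is a $C$ with $|\theta-\beta|\ge e^{-C(1+h(\beta))}$ for all algebraic $\beta$ of degree at most $d$. Such a number is transcendental and has finite irrationality exponent.

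**Corollary 2.**
(a) *If $E$ has ordinary reduction and no CM, then $E_2(E,\omega)$ is strongly transcendental.*
(b) *If $A$ has ordinary reduction, the unit-root subspace of $H(A_0)$ is defined over $\overline{\mathbb Q}$ if and only if $A$ has CM.*

**Corollary 3.**
(a) *If $f\in\operatorname{Hom}^0(A_0,B_0)$ and $f^*H_{dR}(B)\subset H_{dR}(A)$, then $f$ is the reduction of an element of $\operatorname{Hom}^0(A,B)$.*
(b) *For all $A$ and $Y$, the following map is injective:*
$$H_{dR}(A)\otimes_{\operatorname{End}^0A}\operatorname{Hom}^0(Y,A_0)\to H(Y),\qquad \xi\otimes f\mapsto f^*\xi .$$

**Corollary 4.** *Let $E$ have supersingular reduction.*
(a) *Suppose that $E$ has CM by $F$, and let $\omega,\eta$ be an $F$-eigenbasis of $H_{dR}(E)$. Let $0\ne j\in\operatorname{End}E_0$ satisfy $ja=\bar aj$ for $a\in F$. Then $j^*\omega=\theta\eta$ with $\theta$ strongly transcendental.*
(b) *Suppose that $E$ has no CM. Choose a basis of $H(E_0)$ in which all endomorphisms of $E_0$ have algebraic matrices. Then the four coordinates of any basis of $H_{dR}(E)$ are linearly independent over $\overline{\mathbb Q}$.*

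For $p$ inert in $F$, the number $\theta$ in (a) is the period in Ogus's $p$-adic Chowla–Selberg formula [Og].

The last result is a $p$-adic analogue of Schneider's theorem on beta values. Write $\langle\cdot\rangle$ for the fractional part and $B_p(a,b)=\Gamma_p(a)\Gamma_p(b)/\Gamma_p(a+b)$.

**Corollary 5.** *Let $a,b\in\mathbb Q\cap(0,1)$ have least common denominator $m$, with $a+b\neq1$ and $p\nmid 2m$. Put*
$$\Phi=\{t\in(\mathbb Z/m)^\times:\langle ta\rangle+\langle tb\rangle<1\}.$$
*Then $B_p(a,b)$ is algebraic if $p\Phi=\Phi$, and strongly transcendental otherwise. In particular, $\Gamma_p(1/4)$ is strongly transcendental for $p\equiv3\pmod4$, and so is $\Gamma_p(1/3)$ for odd $p\equiv2\pmod3$.*

We do not compute the constants $C$, and we prove no algebraic independence.

*Remark on ramification.* The conjectures of [And, I.5.3] and [AF] exclude the case where $p$ ramifies in $F$, because gamma-product evaluations (see [And, I.4.6.4]) suggested that periods could be algebraic there. Our proof needs no such restriction, and Corollary 4(a) rules this out for $\theta$. In the ramified case a Frobenius may lie in $F$ and so have an algebraic matrix, but $j$ never does. We have not re-examined those evaluations and do not use them.

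### 1.3. The method and its sources

Cohen and Zudilin [CZ] obtain irrationality measures for real Chowla–Selberg quotients in two steps. They realize the quotient through a ratio of a quasi-period to a period. They then use Padé approximants whose denominators are of Apéry type, that is, least common multiples rather than products.

We follow them in using denominators of this type. Our numbers are coefficients of a class of the second kind, and we study Hermite–Padé approximation to $1,I,\dots,I^{T-1}$, where $I$ is its integral. Denominators of Apéry type cost only $e^{O(n\log T)}$ at order $n$. This lets us keep $T$ fixed, which gives the linear dependence on the height in (1).

The new ingredient, in §5, plays a role similar to the rapid convergence of their continued fractions. If the class vanishes on $Y\subset X_0$, then $I$ is meromorphic on the whole tube around $Y$. Since $Y$ is complete with trivial normal bundle, the Padé determinants are then $p$-adically very small.

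The paper [CZ] does not consider Theorem 1, Katz's $E_2$ or the lifting question. It closes with a hope for $p$-adic irrationality results on gamma quotients, which Corollaries 4 and 5 provide as a by-product.

We also borrow the following ideas:

- interpolation determinants, from Laurent [La];
- Chudnovsky's expansion in algebraic coordinates and Hirata-Kohno's auxiliary factor $\mathbb G_a$, as used in [DH, Ga];
- counting sections near a complete subvariety, from the algebraization theorems discussed in [Bo].

## 2. Set-up

We shall prove the following.

**Proposition 6.** *Let $Y\subset X_0$ be an abelian subvariety with $0<\dim Y<\dim X$, and let $d\ge1$. There are a constant $C$ and a finite set $\mathcal Z$ of nonzero abelian subvarieties of $X$ with the following property. If $0\neq\xi\in H_{dR}(X)$ has degree at most $d$ and $\xi|_Z\ne0$ for all $Z\in\mathcal Z$, then*
$$\|\xi|_Y\|\ge e^{-C(1+h(\xi))}\|\xi\|.$$

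*Proof that Proposition 6 implies Theorem 1.* Use induction on $\dim X$, the case $X=0$ being empty. The map $H(f(Y))\to H(Y)$ is injective, so we may replace $Y$ by $f(Y)$, which is nonzero. If $Y=X_0$, then (1) is trivial.

Otherwise Proposition 6 proves (1) unless $\xi|_Z=0$ for one of finitely many $Z\neq0$. In that case $\xi=q^*\xi'$, where $q:X\to X/Z$. As $q^*$ is a fixed injective $\overline{\mathbb Q}$-linear map, $\deg\xi'$ is bounded, $h(\xi')\le h(\xi)+O(1)$ and $\|\xi'\|\gg\|\xi\|$. The map $q_0f$ is generic, so the induction hypothesis applies. ∎

Put $g=\dim X$, $y=\dim Y$ and $r=g-y$, so that $1\le r<g$.

Choose a number field $K$, with local ring $R$ at our place, uniformizer $\pi$ and completion $K_v$. Take $K$ so large that $X$ comes from a projective abelian scheme $\mathcal X/R$, that $Y$ is defined over the residue field, and that the basis $\xi_1,\dots,\xi_{2g}$ of $H_{dR}(X)$ is defined over $K$.

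Since $\mathcal X$ and $Y$ are smooth, some open neighbourhood $\mathcal U$ of the zero section has étale coordinates
$$x=(u_1,\dots,u_y,z_1,\dots,z_r):\mathcal U\to\mathbb A^g_R$$
which vanish on that section and for which $Y\cap\mathcal U$ is defined by $\pi=z_1=\dots=z_r=0$. After shrinking, $\mathcal U=\{s\ne0\}$ for a section $s$ of a very ample line bundle $\mathcal L$.

Extend $U_0=\mathcal U_K$ to a finite affine cover $(U_\alpha)$ of $\mathcal X_K$. Represent $\xi_i$ by a Čech–de Rham cocycle. This consists of closed forms $\omega_{i,\alpha}$ on $U_\alpha$ and a cocycle of functions $\gamma_{i,\alpha\alpha'}$ with $\omega_{i,\alpha}-\omega_{i,\alpha'}=d\gamma_{i,\alpha\alpha'}$. Replacing $(\mathcal L,s)$ by a power, we arrange that
$$sx_\ell\in H^0(\mathcal X_K,\mathcal L),\qquad s\gamma_{i,0\alpha}\in H^0(U_\alpha,\mathcal L). \tag{2}$$

Let $I_i\in K[[x]]$ be the primitive of $\omega_{i,0}$ without constant term. For $\beta\in\overline{\mathbb Q}_p^{\,2g}$ put
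$$\xi_\beta=\sum\beta_i\xi_i,\qquad I_\beta=\sum\beta_iI_i .$$

Let $T,D,n$ be integers with
$$3\le T\le D,\qquad n\ge DT^{1/g},$$
and put $N=D^gT$. Consider the $N$ power series
$$x^\mu I_\beta^{\,j},\qquad \mu\in\{0,\dots,D-1\}^g,\quad 0\le j<T. \tag{3}$$
Let $\mathbf M(\beta)$ be the matrix whose rows list their coefficients of total degree at most $n$.

For a multi-index $\nu$, the symbol $|\nu|$ is the sum of its entries. Constants $c,c_1,c_2,\ldots\ge1$ depend only on the geometric data fixed above. They do not depend on $d,\beta,T,D$ or $n$. The unnumbered constant $c$ may change between uses.

## 3. Denominators and a lower bound

**Lemma 7.** *There is a positive integer $\delta\le e^{c_1n\log T}$ such that the entries of $\delta\mathbf M(\beta)$ are polynomials in $\beta$ with coefficients in $\mathcal O_K$.*

*Suppose that $\beta$ is algebraic, of degree at most $d$ and height $h$, with one coordinate equal to $1$. Then every nonzero $N\times N$ minor $\Delta$ of $\delta\mathbf M(\beta)$ satisfies*
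$$\log|\Delta|\ge-c_2\,d\,N\,(Th+n\log T).$$

*Proof.* Write $\omega_{i,0}=\sum_\ell a_{i\ell}\,dx_\ell$. By spreading out the étale coordinates, the series $a_{i\ell}$ are integral at almost all finite places. By the implicit function theorem they have positive radius of convergence at every place. Hence there is an integer $\kappa\ge1$ such that $\kappa^{|\nu|+1}$ times the coefficient of $x^\nu$ in $a_{i\ell}$ lies in $\mathcal O_K$. (This is Eisenstein's theorem.)

The identity $\sum_\ell x_\ell\partial_\ell I_i=\sum_\ell x_\ell a_{i\ell}$ shows that $|\nu|\kappa^{|\nu|}$ is a denominator for the coefficient of $x^\nu$ in $I_i$.

Consider a coefficient of degree at most $n$ in a product of $j<T$ of the series $I_i$. It is a sum of terms with denominators $\kappa^nm_1\cdots m_j$, where $m_1\ge\dots\ge m_j\ge1$ and $\sum m_k\le n$. Since $m_k\le n/k$, we may take
$$\delta=\kappa^n\prod_{k=1}^{T}\operatorname{lcm}(1,2,\dots,\lfloor n/k\rfloor).$$
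Chebyshev's bound $\operatorname{lcm}(1,\dots,m)\le4^m$ gives $\log\delta\le c_1n\log T$.

Now let $\beta$ be as stated. At a finite place $w$, the entries of $\delta\mathbf M(\beta)$ are at most $\max_i|\beta_i|_w^T$.

At an archimedean place $w$, all the $I_i$ are bounded by $1/(2g)$ on a fixed polydisc. By Cauchy's inequality the entries are at most $\delta e^{cn}\max_i|\beta_i|_w^T$.

Therefore
$$h(\Delta)\le N(\log N+Th+cn+\log\delta).$$
We have $\log N=g\log(DT^{1/g})\le gn$. Liouville's inequality $\log|\Delta|\ge-[K(\beta):\mathbb Q]\,h(\Delta)$ finishes the proof. ∎

## 4. A nonzero minor

We use the following special case of Philippon's zero estimate [Ph, Théorème 2.1].

> Let $G$ be a connected commutative complex algebraic group of dimension $2g$, with a locally closed embedding in a projective space $\mathbb P$. There is a constant $c_0\ge1$ with the following property. Let $W$ be a subspace of $\operatorname{Lie}(\mathbb G_a\times G)$. Suppose that a form of bidegree $(T,D')$ on $\mathbb P^1\times\mathbb P$ is not identically zero on $\mathbb G_a\times G$, and vanishes at the origin along $W$ to order greater than $(2g+1)S$. Then there is a connected algebraic subgroup $G'\subsetneq\mathbb G_a\times G$ with
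> $$S^{\ell}\deg_{T,D'}G'\le c_0\,T\,D'^{\,2g},\qquad \ell=\dim W/(W\cap\operatorname{Lie}G'). \tag{4}$$

Here $\deg_{T,D'}$ is the degree of the Zariski closure with respect to $\mathcal O(T,D')$.

**Lemma 8.** *There is a constant $c_3$, and for each $T$ a finite set $\mathcal Z_T$ of nonzero abelian subvarieties of $X$, with the following property. If $\beta$ is algebraic, $\xi_\beta|_Z\ne0$ for all $Z\in\mathcal Z_T$, and $n\ge c_3DT^{1/g}$, then $\mathbf M(\beta)$ has rank $N$.*

*Proof.* Embed $\overline{\mathbb Q}$ in $\mathbb C$. Let $\operatorname{pr}:G\to X$ be the universal vector extension. Its kernel $V$ is a vector group of dimension $g$.

Start with any locally closed embedding $\iota:G\to\mathbb P^e$. Embed $G$ by $(\iota,\operatorname{pr})$, followed by the embedding of $X$ given by $\mathcal L$ and the Segre map. Every connected subgroup $G''\subset G$ then satisfies
$$\deg \operatorname{pr}(G'')\le\deg G''. \tag{5}$$
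Indeed, expand $(\mathcal O(1)+\mathcal L)^{\dim G''}$ on the closure of $G''$. All terms are nonnegative, and one is a positive integer multiple of $\deg\operatorname{pr}(G'')$.

Let $\mathcal Z_T$ be the set of nonzero abelian subvarieties of degree at most $c_0T$. It is finite, since their period lattices are sublattices of bounded covolume in a fixed Euclidean lattice. Like all abelian subvarieties of $X_{\mathbb C}$, they are defined over $\overline{\mathbb Q}$.

We have $G(\mathbb C)=H_1(X,\mathbb C)/H_1(X,\mathbb Z)$, so $\operatorname{pr}^*\xi_i$ is the class of an invariant form $\lambda_i$. On the affine variety $\operatorname{pr}^{-1}(U_0)$ we can therefore write
$$\operatorname{pr}^*\omega_{i,0}=\lambda_i+d\psi_i,$$
with $\psi_i$ regular and $\psi_i(0)=0$. Define $\lambda_\beta$ and $\psi_\beta$ by linearity. For $\zeta$ near $0$ in $\operatorname{Lie}G$,
$$I_\beta(\operatorname{pr}\exp\zeta)=\lambda_\beta(\zeta)+\psi_\beta(\exp\zeta). \tag{6}$$

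Suppose that the rank is less than $N$. Then there is a nonzero polynomial $Q(x,t)$, of degree $<D$ in each $x_\ell$ and $<T$ in $t$, such that $Q(x,I_\beta)$ vanishes to order greater than $n$.

The rational function $Q(x\circ\operatorname{pr},\,t+\psi_\beta)$ on $\mathbb G_a\times G$ is nonzero, because its $g+1$ arguments are algebraically independent. By (6), it vanishes to order greater than $n$ along the hyperplane
$$W=\{(\lambda_\beta(\zeta),\zeta):\zeta\in\operatorname{Lie}G\}.$$

Write the functions $x_\ell\circ\operatorname{pr}$ and $\psi_i$ as quotients of forms of a fixed degree $e_0\ge1$, with a common denominator that is nonzero at the origin. Clearing denominators gives a form of bidegree $(T,D')$, where $D'=e_0(g+1)D$.

Put $S=\lceil2c_0D'T^{1/g}\rceil$, and choose $c_3$ so that $n\ge(2g+1)S$. We obtain a subgroup $G'$ satisfying (4). Let $k=\dim G'\le2g$.

*Suppose that $\operatorname{Lie}G'\not\subset W$.* Then $\ell=2g+1-k\ge1$. We have
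$$\deg_{T,D'}G'=a_0D'^{\,k}+a_1TD'^{\,k-1}$$
with nonnegative integers $a_0,a_1$, not both zero. This is at least $TD'^{\,k-1}$. So (4) gives $(S/D')^\ell\le c_0$, which is false.

*Hence $\operatorname{Lie}G'\subset W$,* and $\ell=2g-k$. The group $G'\cap\mathbb G_a$ is finite, hence trivial. So $G'$ maps isomorphically onto a subgroup $G''\subset G$. Since $\deg_{T,D'}G'\ge D'^{\,k}\deg G''$, inequality (4) gives
$$(S/D')^{2g-k}\deg G''\le c_0T .$$
As $(S/D')^g>c_0T$, this forces $k>g$. Thus $Z=\operatorname{pr}(G'')$ is nonzero, and $Z\in\mathcal Z_T$ by (5).

The invariant forms $\lambda_\beta$ and $dt$ agree on $G'$, so the pullback of $\xi_\beta|_Z$ to $G'$ is zero. The surjection $G'\to Z$ has a vector group as kernel, so it is an isomorphism on $H^1$. Hence $\xi_\beta|_Z=0$, a contradiction. ∎

## 5. The estimate on the tube

Let $]Y[$ be the tube of $Y$, that is, the rigid analytic open subspace of $\mathcal X_{K_v}^{an}$ whose points reduce into $Y$.

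Since $Y$ is smooth and proper, its crystalline cohomology is its rigid cohomology [Be, Proposition 1.9]. By definition, the latter is the de Rham cohomology of $]Y[$. Under these standard identifications, $\xi\mapsto\xi|_Y$ is restriction of de Rham classes to the tube. Put
$$\mathcal N=\{\beta\in\overline{\mathbb Q}_p^{\,2g}:\ \xi_\beta|_Y=0\}.$$
This subspace is defined over $K_v$. Below, $L$ denotes a finite extension of $K_v$.

**Lemma 9.** *For $\beta\in\mathcal N\cap L^{2g}$ there is an analytic section $\sigma$ of $\mathcal L$ on $]Y[_L$ such that $\sigma/s$ has Taylor series $I_\beta$ at the origin.*

*Proof.* In degree one, the Čech hypercohomology of an admissible cover injects into hypercohomology. So the cocycle representing $\xi_\beta$ becomes a coboundary on the tube. That is, there are analytic functions $J_\alpha$ on $U_\alpha^{an}\cap\,]Y[_L$ with
$$dJ_\alpha=\sum_i\beta_i\omega_{i,\alpha},\qquad J_\alpha-J_{\alpha'}=\sum_i\beta_i\gamma_{i,\alpha\alpha'}.$$
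Subtract a common constant so that $J_0(0)=0$. Then $J_0$ has Taylor series $I_\beta$. By (2), the sections $sJ_\alpha+\sum_i\beta_i\,s\gamma_{i,0\alpha}$ are analytic, and they glue to an extension of $sJ_0$. ∎

For $F=\sum F_{ab}u^az^b\in L[[u,z]]$ and $\varpi\in L^\times$, put
$$\|F\|_\varpi=\sup_{a,b}|F_{ab}|\,|\varpi|^{|b|}.$$
The next lemma is the key point. It says that a dominant term can always be found with small degree in the directions along $Y$.

**Lemma 10.** *Let $|\pi|<|\varpi|<1$. Let $F$ be the Taylor series of $\sigma/s^M$, where $\sigma$ is an analytic section of $\mathcal L^M$ on $]Y[_L$. Then $\|F\|_\varpi$ is finite, and the supremum is attained at an index $(a,b)$ with $|a|\le M\deg Y$.*

*Proof.* We first construct a model of the closed tube of radius $|\varpi|$.

Cover $Y$ by finitely many affine open sets $\mathcal W\subset\mathcal X$, including $\mathcal U$. Choose them with étale coordinates $(u',z')$ in which $Y$ is defined by $\pi=z'=0$. Pull back $\mathcal W_{\mathcal O_L}\to\mathbb A^g$ along $(u',w')\mapsto(u',\varpi w')$, and complete $p$-adically.

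The result is a smooth formal $\mathcal O_L$-scheme. Its generic fibre is the part of the tube over $Y\cap\mathcal W$ where all $|z_i'|\le|\varpi|$. Its special fibre is $(Y\cap\mathcal W)\times\mathbb A^r$, over the residue field $k_L$.

On an overlap we have $z''=Az'+\pi B$, for a matrix $A$ and a vector $B$ of regular functions. Hence
$$w''=Aw'+(\pi/\varpi)B .$$
The pieces therefore glue to a quasi-compact smooth formal scheme $\mathfrak V$. Since $|\pi/\varpi|<1$, the transition maps reduce to $w''=Aw'$. So the special fibre of $\mathfrak V$ is the normal bundle of $Y$ in $X_0$. This bundle is trivial, because $Y$ is an abelian subvariety.

We may assume $F\ne0$. After multiplying $\sigma$ by an element of $L^\times$, it extends to a section on $\mathfrak V$ with nonzero reduction
$$\bar\sigma\in H^0(Y\times\mathbb A^r,\mathcal L^M)=H^0(Y_{k_L},\mathcal L^M)\otimes k_L[v_1,\dots,v_r],$$
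where the $v_i$ are global linear coordinates on the normal bundle.

Over $\mathcal U$, the functions $u$ and $w=z/\varpi$ are étale coordinates on $\mathfrak V$. Thus $F(u,\varpi w)\in\mathcal O_L[[u,w]]$, and its reduction is the expansion of $\bar\sigma/s^M$.

A nonzero section of $\mathcal L^M$ on $Y$ has a divisor of degree $M\deg Y$. Its order at the origin is therefore at most $M\deg Y$. Apply this to a nonzero coefficient of the polynomial $\bar\sigma$. If $\mathfrak m$ is the maximal ideal of $\mathcal O_{Y,0}$, we get
$$\bar\sigma/s^M\notin\mathfrak m^{M\deg Y+1}\,\mathcal O_{Y,0}[v].$$
The coordinates $v$ and $w$ differ by an element of $GL_r(\mathcal O_{Y,0})$, so the same holds with $w$ in place of $v$. Hence $F(u,\varpi w)$ has a unit coefficient at some $u^aw^b$ with $|a|\le M\deg Y$. ∎

**Lemma 11.** *Let $\beta\in\mathcal N$ with $\|\beta\|\le1$. Every $m\times m$ minor $\Delta$ of $\mathbf M(\beta)$ with $m\ge N/2$ satisfies*
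$$\log|\Delta|\le-m\left(c_4^{-1}DT^{1/r}-c_4n\right).$$

*Proof.* Choose $L$ containing the $\beta_i$ and $\tau=\pi^{1/4}$, and put $\varpi=\tau^2$. Lemma 10 applies to both $\tau$ and $\varpi$.

Let $F_1,\dots,F_m$ be the series (3) belonging to the rows of $\Delta$. We may assume that they are linearly independent. Let $\mathcal F$ be their $L$-span. By (2) and Lemma 9, every element of $\mathcal F$ satisfies the hypothesis of Lemma 10 with $M=(g+1)D$. Put
$$\Lambda=\{(a,b)\in\mathbb N^y\times\mathbb N^r:\ |a|\le M\deg Y\}.$$

For any set $\Sigma$ of $m$ indices, of arbitrary degrees, let $\Delta_\Sigma$ be the determinant of the corresponding coefficients of the $F_i$. Put $b(\Sigma)=\sum_{(a,b)\in\Sigma}|b|$.

*Step 1: the quantity $|\Delta_\Sigma|\,|\varpi|^{b(\Sigma)}$ attains its maximum at some $\Sigma_0\subset\Lambda$.*

A change of basis of $\mathcal F$ multiplies all the $\Delta_\Sigma$ by the same scalar. So for this step we may use an $\mathcal O_L$-basis of the unit ball of $(\mathcal F,\|\cdot\|_\varpi)$. After the substitution $z=\varpi w$, its coefficient matrix is integral. Thus all the quantities in question are at most $1$.

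An $\mathcal O_L$-combination of this basis with at least one unit coefficient has norm $1$. By Lemma 10 it has a unit entry in a column belonging to $\Lambda$. So the rows, restricted to $\Lambda$, are linearly independent over $k_L$. Some minor with columns in $\Lambda$ is therefore a unit.

*Step 2: $b(\Sigma_0)$ is large.*

Define a real number $B>-1$ by
$$(M\deg Y+1)^y(B+1)^r=m/2 .$$
At most $m/2$ elements of $\Lambda$ have $|b|<B$, so $b(\Sigma_0)\ge mB/2$. Since $m\ge D^gT/2$ and $g-y=r$, we have $B+1\ge DT^{1/r}/c$. Hence
$$b(\Sigma_0)\ge\frac m2\left(c^{-1}DT^{1/r}-1\right). \tag{7}$$

*Step 3: comparison of the two radii.*

Apply Lemmas 9 and 10 to a fixed basis of $\mathcal N$. This gives $\|I_\beta\|_\tau\le e^c$, uniformly in $\beta$. Hence $\|F_i\|_\tau\le e^{cT}$, and
$$|\Delta_{\Sigma_0}|\,|\tau|^{b(\Sigma_0)}\le\prod_i\|F_i\|_\tau\le e^{cmT}.$$
The columns of $\Delta$ have degree at most $n$. By Step 1,
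$$|\Delta|\,|\varpi|^{mn}\le|\Delta_{\Sigma_0}|\,|\tau|^{2b(\Sigma_0)}\le e^{cmT}|\tau|^{b(\Sigma_0)}.$$
The lemma follows from (7) and $T\le n$. ∎

## 6. Proof of Proposition 6

Since $r<g$, we can fix an integer $T\ge3$, depending on $d$, such that
$$c_4^{-1}T^{1/r}\ge2c_3T^{1/g}\,(c_4+5c_2d\log T). \tag{8}$$
Take $\mathcal Z=\mathcal Z_T$.

Let $\xi=\xi_\beta$ be as in the proposition. Dividing by a coordinate of largest absolute value, we may assume that $\|\beta\|=1$ and that one coordinate is $1$. Put $h=h(\xi)$ and $\varepsilon=\|\xi|_Y\|$.

A fixed linear projection onto $\mathcal N$ gives $\beta'\in\mathcal N$ with $\|\beta-\beta'\|\le c_5\varepsilon$. We may assume $c_5\varepsilon\le1$, and then $\|\beta'\|\le1$. Put
$$D=\lceil T(1+h)\rceil,\qquad n=\lceil c_3DT^{1/g}\rceil,\qquad\Theta=5c_2\,d\,n\log T .$$

By Lemma 8, $\delta\mathbf M(\beta)$ has a nonzero $N\times N$ minor $\Delta$. Since $Th\le n$, Lemma 7 gives
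$$|\Delta|\ge e^{-2c_2dNn\log T}>e^{-N\Theta/2}. \tag{9}$$

By (8) we have $c_4^{-1}DT^{1/r}-c_4n\ge\Theta$. As $|\delta|\le1$, Lemma 11 shows that every minor of $\delta\mathbf M(\beta')$ of size $m\ge N/2$ has absolute value at most $e^{-N\Theta/2}$.

Write each row of $\delta\mathbf M(\beta)$ as the corresponding row of $\delta\mathbf M(\beta')$ plus an error row. The entries are polynomials over $\mathcal O_K$. So rows of the first kind have norm at most $1$, and error rows have norm at most $c_5\varepsilon\le1$. Expand $\Delta$ by multilinearity.

- A term with at least $N/2$ rows of the first kind is at most $e^{-N\Theta/2}$, by Laplace expansion along those rows.
- Every other term is at most $(c_5\varepsilon)^{N/2}$.

By (9) and the ultrametric inequality, $c_5\varepsilon>e^{-\Theta}$. Since $T$ is fixed, $\Theta=O(1+h)$. This proves Proposition 6, and hence Theorem 1. ∎

## 7. Proofs of the corollaries

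We work up to isogeny, where reduction is exact by Poincaré's reducibility theorem. We use three observations.

**(A)** Given $f\in\operatorname{Hom}^0(Y,X_0)$, choose an abelian subvariety $Z\subset X$ of least dimension such that $f$ factors through $Z_0$. The resulting map $Y\to Z_0$ is generic. If $f$ also factors through $Z'_0$, genericity forces $Z\to X/Z'$ to vanish. So $Z=Z(f)$ is the smallest such subvariety. By Theorem 1,
$$\xi\in H_{dR}(X),\quad f^*\xi=0\quad\Longrightarrow\quad\xi|_{Z(f)}=0 .$$

**(B)** Let $f$ be generic, and let $\xi',\xi''\in H_{dR}(X)$ be linearly independent with $f^*\xi'=\theta f^*\xi''$. Then $\theta$ is strongly transcendental. To see this, apply (1) to $\xi'-\beta\xi''$ for algebraic $\beta$. Its norm is bounded below, its height is at most $h(\beta)+O(1)$, and its image is $(\theta-\beta)f^*\xi''$.

**(C)** If $a\theta^k$ is strongly transcendental for some $a\in\overline{\mathbb Q}^\times$ and some integer $k\ne0$, then so is $\theta$. Indeed, $t\mapsto at^k$ is Lipschitz near $\theta$, preserves bounded degree, and satisfies $h(a\beta^k)\le|k|h(\beta)+h(a)$.

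### Corollary 3

(a) Let $Z=Z((1,f))\subset A\times B$. The classes $(f^*\xi,-\xi)$, for $\xi\in H_{dR}(B)$, are algebraic and form a space of dimension $2\dim B$. By (A) they vanish on $Z$, so $\dim Z\le\dim A$.

The projection $Z\to A$ is surjective, because its reduction is. It is therefore an isogeny. So $Z$ is the graph of an element of $\operatorname{Hom}^0(A,B)$, and this element reduces to $f$.

(b) Suppose that $\sum_{i=1}^kf_i^*\xi_i=0$. Put $f=(f_i):Y\to A_0^k$. Let $(e_{ij})\in M_k(\operatorname{End}^0A)$ be a projector of $A^k$ onto $Z(f)$. Then $f_i=\sum_je_{ij}f_j$. By (A), $\sum_ie_{ij}^*\xi_i=0$ for each $j$. Hence
$$\sum_i\xi_i\otimes f_i=\sum_j\Big(\sum_ie_{ij}^*\xi_i\Big)\otimes f_j=0 .\qquad∎$$

### Corollary 2

Let $\phi$ be the Frobenius endomorphism of the reduction, relative to a finite field over which all its endomorphisms are defined. It is central, and $\phi^*$ is semisimple with algebraic eigenvalues. The unit-root subspace $U$ is the sum of the eigenspaces whose eigenvalues are $p$-adic units. In the ordinary case, $U$ is complementary to the space of holomorphic forms.

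(a) Since $E_0$ is ordinary, $\phi\notin\mathbb Q$. Every nonzero quotient of $E^2$ maps onto $E$, and $\operatorname{Hom}(E^2,E)=\mathbb Z^2$. Hence $(1,\phi):E_0\to E_0^2$ is generic.

Let $\alpha$ be the unit eigenvalue and $\theta=E_2(E,\omega)/12$. Then
$$\phi^*\eta-\alpha\eta=\theta\,(\phi^*\omega-\alpha\omega).$$
Apply (B) with $\xi'=(-\alpha\eta,\eta)$ and $\xi''=(-\alpha\omega,\omega)$, and then (C).

(b) Put $\mathcal D=\operatorname{End}^0A$. The space $U$ is $\mathcal D$-stable. If $A$ has CM, then $U$ is a sum of eigenlines of a CM algebra in $\mathcal D$, so it is defined over $\overline{\mathbb Q}$.

Conversely, suppose that $U$ is spanned by $U'=U\cap H_{dR}(A)$. Write $U=\ker P(\phi^*)$, where $P=\sum a_it^i\in\overline{\mathbb Q}[t]$. For $\xi\in U'$, Corollary 3(b) gives $\sum_i a_i\xi\otimes\phi^i=0$. Let $\gamma$ be a $\overline{\mathbb Q}$-linear endomorphism of $H_{dR}(A)$ commuting with $\mathcal D$. Applying $\gamma\otimes1$ shows that $\gamma\xi\in U'$.

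Thus $U'$ is stable under the semisimple algebra $\mathcal D\otimes\overline{\mathbb Q}$ and under its commutant. It is therefore a sum of full eigenspaces of the centre $F$ of $\mathcal D$. The holomorphic forms are an $F$-stable complement, so they are the sum of the remaining eigenspaces.

Over $\mathbb C$, the Hodge cocharacter consequently takes values in the torus $\operatorname{Res}_{F/\mathbb Q}\mathbb G_m$. The Mumford–Tate group is then a torus, which means that $A$ has CM. ∎

### Corollary 4

(a) The relation $ja=\bar aj$ shows that $j^*$ exchanges the two eigenlines. Since $\operatorname{Hom}^0(E^2,E)=F^2$ and $j\notin F$, the map $(1,j)$ is generic. Apply (B) with $\xi'=(0,\omega)$ and $\xi''=(\eta,0)$.

(b) A basis as in the statement exists because the quaternion algebra $\operatorname{End}^0E_0$ splits over $\overline{\mathbb Q}$. In it, the matrices of a $\mathbb Q$-basis of that algebra form a $\overline{\mathbb Q}$-basis of $M_2(\overline{\mathbb Q})$.

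Let $\omega,\eta$ be a basis of $H_{dR}(E)$, written as column vectors. As $\operatorname{End}^0E=\mathbb Q$, Corollary 3(b) says that $P\omega+Q\eta=0$, with $P,Q\in M_2(\overline{\mathbb Q})$, forces $P=Q=0$. Taking $P$ and $Q$ with zero second row gives the claim. ∎

### Corollary 5

The Fermat curve $x^m+y^m=1$ has good reduction at $p$ and carries an action of $\mu_m^2$. We recall the standard decomposition of its Jacobian. There is an isogeny factor $A$ on which the group algebra acts through $\mathbb Q(\zeta_m)$, with $2\dim A=[\mathbb Q(\zeta_m):\mathbb Q]$, such that $H_{dR}(A)$ has the eigenbasis
$$\omega_t=x^{m\langle ta\rangle-1}\,y^{m\langle tb\rangle-m}\,dx,\qquad t\in(\mathbb Z/m)^\times .$$
The holomorphic forms are spanned by the $\omega_t$ with $t\in\Phi$.

The $p$-power Frobenius of the curve induces $\phi\in\operatorname{End}^0A_0$, with $\phi\zeta_m=\zeta_m^p\phi$. Coleman's formula ([Co, Theorem 1.7]; see also [Kas]) gives, for $p\nmid2m$,
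$$\phi^*\omega_t=\rho_t\,B_p(\langle pta\rangle,\langle ptb\rangle)^{-1}\,\omega_{pt},\qquad\rho_t\in\overline{\mathbb Q}^\times. \tag{10}$$

An element of $\operatorname{End}^0A_0$ lifts to $\operatorname{End}^0A$ exactly when it preserves the Hodge filtration [BO, Theorem 3.15]. So $\phi$ lifts exactly when $p\Phi=\Phi$. In that case its matrix is algebraic, and (10) with $t=p^{-1}$ shows that $B_p(a,b)$ is algebraic.

Suppose now that $p\Phi\ne\Phi$, and let $Z=Z((1,\phi))\subset A^2$. We have
$$(\zeta_m,\zeta_m^p)\circ(1,\phi)=(1,\phi)\circ\zeta_m .$$
By minimality, $Z$ is stable under $(\zeta_m,\zeta_m^p)$. Hence $\mathbb Q(\zeta_m)$ acts on $Z$, and $\dim Z$ is a multiple of $\dim A$.

The projection $Z\to A$ is surjective. It is not an isogeny, since $\phi$ does not lift. Therefore $Z=A^2$, and $(1,\phi)$ is generic. Apply (B) with $\xi'=(0,\omega_{p^{-1}})$ and $\xi''=(\omega_1,0)$. By (10) and (C), $B_p(a,b)$ is strongly transcendental.

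Finally, $-\Phi$ is the complement of $\Phi$, so this applies whenever $p\equiv-1\pmod m$. The reflection formula $\Gamma_p(x)\Gamma_p(1-x)=\pm1$ gives
$$B_p(\tfrac14,\tfrac14)^2=\pm\Gamma_p(\tfrac14)^4,\qquad B_p(\tfrac13,\tfrac13)=\pm\Gamma_p(\tfrac13)^3 .$$
The last assertions follow from (C). ∎
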